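\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[thm]{Problem}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fa}{\mathfrak{a}}

\begin{document}
\title{On Identities of $n\times n$ Matrices\\ in Large Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be an infinite field, and let $A$ be a finite dimensional associative $K$-algebra. Kemer proved that when $\mathrm{char}(K)=0$, the polynomial identities of $A$ have a finite basis. In odd characteristic, Koshlukov proved the same for $A=M_2(K)$.

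Here we treat all the primes that are large in terms of $\dim A$. We show that for these primes the identities of $A$ have a finite multilinear basis, of degree bounded in terms of $\dim A$. For every $n$, one finite set of integer polynomials is a basis for the identities of $M_n(K)$ in all but finitely many characteristics. For the same primes, Procesi's question on the reduction of the ring of generic matrices modulo $p$ has a positive answer. The proof combines trace identities with a generic freeness theorem in infinitely many variables.
\end{abstract}

\tableofcontents

\section{Introduction}

In characteristic zero, the polynomial identities of any associative algebra follow from finitely many of them \cite{Ke}. In positive characteristic this is false \cite{Be,Gri,Shch}, and even the identities of matrix algebras are poorly understood.

Let $K$ be an infinite field and $A$ a $K$-algebra. A \underline{basis} for the identities of $A$ is a set of identities from which all the others follow by substitutions and ideal operations. For a commutative ring $\Lambda$, let $R_n(\Lambda)$ be the $\Lambda$-algebra generated by countably many generic $n\times n$ matrices.

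\begin{problem}\label{prob}
Let $\mathrm{char}(K)=p>0$.
\begin{enumerate}
\item Do the identities of $M_n(K)$, or of a given finite dimensional associative $K$-algebra, have a finite basis?
\item (Procesi \cite{Pr1}) Is $R_n(\Z)/pR_n(\Z)\to R_n(\mathbb F_p)$ an isomorphism? In other words, do all the identities in characteristic $p$ come from characteristic zero?
\end{enumerate}
\end{problem}

For recent accounts of the first question see \cite{BCD,Dr}. The closest earlier results are the following.
\begin{itemize}
\item Razmyslov \cite{Ra} found a finite basis for $M_2(K)$ in characteristic zero, and Koshlukov \cite{Ko} found one for every $p\neq2$. We know of no published result that gives a finite basis for $M_n(K)$ with $n\geq3$ and $p>0$.
\item The identities in a \emph{fixed} number of variables are finitely based. This is due to Kemer over infinite fields and to Belov over Noetherian rings (see \cite{BRV}). In characteristic zero, a fixed number of variables accounts for all the identities of a finite dimensional algebra. That reduction is not available in characteristic $p$.
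\item The second question has a negative answer for $n=p=2$ \cite{Sch}, and Kemer showed that for every $p$ it fails for some $n$. The answer is positive for two generic $3\times3$ matrices when $p>3$. See \cite{KA} for both statements.
\end{itemize}

The same ring governs the pro-$p$ identities of linear groups, and there too the size of $p$ has mattered. Zubkov \cite{Zu} used generic matrices to produce an identity for $n=2$ and $p\neq2$. Ben-Ezra and Zelmanov \cite{BZ} did so for $n=2$ over rings of characteristic $2$, and Zelmanov \cite{Ze} announced the case $p\gg n$. Lubotzky and Shusterman \cite{LS} have completed the case $n=2$ and announced the general case. So the existence of identities is settled, or about to be, while the structure of the ring of generic matrices in characteristic $p$ is not.

We solve Problem \ref{prob} for $p\gg n$. The main result is the following (see \S\ref{sec:main}).

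\begin{thm}\label{thm:main}
For every $d$ there is an integer $N$ with the following property. Let $K$ be an infinite field whose characteristic is zero or greater than $N$. Then the identities of every associative $K$-algebra of dimension $d$ follow from its multilinear identities of degree at most $N$. In particular, they have a finite basis.
\end{thm}

For matrices, the basis does not depend on the field.

\begin{thm}\label{thm:matrix}
For every $n$ there are an integer $N$ and multilinear polynomials $f_1,\dots,f_m$ with integer coefficients such that:
\begin{enumerate}
\item They form a basis for the identities of $M_n(K)$, for every infinite field $K$ whose characteristic is zero or greater than $N$.
\item They form a basis for the identities of the $\Z[1/N!]$-algebra $M_n(\Z[1/N!])$.
\item For every prime $p>N$ we have $R_n(\Z)/pR_n(\Z)\cong R_n(\mathbb F_p)$.
\end{enumerate}
\end{thm}

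The point of both theorems is that one finite set of primes is excluded for all degrees and all numbers of variables at once. We get no usable value for $N$, and we say nothing about the primes below it. Nor do we decide whether a free pro-$p$ group is linear as an abstract group \cite[Conjecture 3]{LS}.

As in Kemer's theory and in \cite{BZ}, the proof starts from an ideal of the generic algebra that absorbs traces. Three further ingredients carry it to characteristic $p$. The first is a generic freeness theorem for modules over trace rings in infinitely many variables. The second says that an inclusion between the identities of two finite dimensional algebras has a finite certificate. The third is a short complex whose homology detects new identities.

We recall what we need from characteristic zero in \S\ref{sec:Kemer}, and prove the two theorems in \S\ref{sec:main}. In \S\ref{sec:remarks} we derive consequences for torsion in relatively free rings and for the universal representation of a free pro-$p$ group, and we point out where large $p$ is used.

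Algebras are associative and need not have an identity element, and $\hat A$ is $A$ with one adjoined. All fields of coefficients are infinite, except for $\mathbb F_p$ above and in \S\ref{sec:remarks}. We write $F$ for the free algebra without constant term on $X=\{x_1,x_2,\dots\}$, and $T(A)\subseteq F$ for the T-ideal of identities of $A$. We put $R(A)=F/T(A)$. If $M$ is graded by multidegree in $X$, then $M_\alpha$ is its component of multidegree $\alpha$, and $M(k)$ is the sum of the components that involve only $x_1,\dots,x_k$. The letter $L$ always denotes an algebraically closed field of characteristic zero.

\section{Review of Kemer's approach}\label{sec:Kemer}

\subsection{The generic algebra}

Let $A$ be an algebra over a commutative ring $\Lambda$, free with basis $b_1,\dots,b_d$. Denote
\[
V=\bigoplus_i\Lambda x_i,\qquad P=\Lambda[\xi_{ia}\mid i\geq1,\ 1\leq a\leq d]=\mathrm{Sym}(V^{\oplus d}).
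\]
The \underline{generic elements} are $\xi_i=\sum_a\xi_{ia}\otimes b_a\in P\otimes A$. When $\Lambda$ is an infinite field, they generate a copy of $R(A)$. The ring $P$ is multigraded and linear substitutions of the variables act on it, compatibly with $F\to P\otimes A$.

Over $L$, the module $P\otimes V^{\otimes c}$ is a direct sum of Schur functors of $V$. By Pieri's rule, their partitions have at most $d+c$ rows.

\subsection{An ideal that absorbs traces}

We use the following results of Kemer \cite{Ke}. See also \cite{AGPR,AKK}.

\begin{thm}\label{thm:Kemer}
Over $L$ the following hold.
\begin{enumerate}
\item The T-ideals of $F$ satisfy the ascending chain condition.
\item A T-ideal that contains a Capelli polynomial is $T(A)$ for some finite dimensional $A$. This applies to every T-ideal that contains the identities of a finite dimensional algebra.
\item A non-zero finite dimensional algebra has the same identities as a product $B=B_1\times\dots\times B_r$ of non-zero finite dimensional algebras with the following property. Let $J_i$ be the radical of $B_i$, let $t_i=\dim B_i/J_i$, and let $s_i\geq0$ be least with $J_i^{s_i+1}=0$. Then for every $\nu$ there is a multilinear polynomial outside $T(B_i)$ that alternates in $\nu$ sets of $t_i$ variables and in $s_i$ sets of $t_i+1$ variables, all these sets being disjoint.
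\end{enumerate}
\end{thm}

Let $B$ be as in Part 3, and form $P$ from a basis of $B$ adapted to the factors. The ring $\cP=P\times\dots\times P$ ($r$ copies) acts on $P\otimes B$ factor by factor. For $b\in B$, let $\tau_i(b)$ be the trace of left multiplication by $b$ on $B_i/J_i$. Evaluating at the generic elements, every $w\in F$ gives
\[
\tau(w)=(\tau_1(w),\dots,\tau_r(w))\in\cP .
\]
Let $C\subseteq\cP$ be the subalgebra with $1$ generated by these elements. Let $(t,s)$ be the lexicographically largest of the pairs $(t_i,s_i)$. The next two lemmas are standard.

\begin{lem}\label{lem:absorb}
There is a multilinear $f\notin T(B)$ such that in $P\otimes B$, for all $w\in F$,
\begin{equation}\label{eq:absorb}
\tau(w)\,f(x_1,x_2,\dots)=\sum_{j=1}^t f(x_1,\dots,wx_j,\dots).
\end{equation}
Hence the image $\fa$ in $R(B)$ of the T-ideal generated by $f$ is a $C$-module.
\end{lem}

\begin{proof}
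Take $f$ as in Part 3 for a factor with $(t_i,s_i)=(t,s)$, with $\nu$ greater than all the $s_i$. Let $x_1,\dots,x_t$ be one of its smaller alternating sets. Evaluate $f$ in any $B_i$, on elements that lie either in a fixed semisimple complement of $J_i$ or in $J_i$. In a non-zero evaluation, every alternating set of more than $t_i$ variables takes a value in $J_i$.

If $(t_i,s_i)<(t,s)$, this requires more than $s_i$ radical values, so $f\in T(B_i)$. If $(t_i,s_i)=(t,s)$, the larger sets use up all $s$ radical values. So, as a function of $x_1,\dots,x_t$, the polynomial $f$ is an alternating $t$-linear map on the $t$-dimensional space $B_i/J_i$. In both cases (\ref{eq:absorb}) holds on $B_i$.
\end{proof}

\begin{lem}\label{lem:finite}
For every $k$, the algebra $C(k)$ is finitely generated and $\fa(k)$ is a finitely generated $C(k)$-module. The quotient of $C(k)$ by the ideal generated by the $\tau(w)$, with $w$ a word of length at least $2$, is finite dimensional.
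\end{lem}

\begin{proof}
After padding with zeros, $\tau$ is the trace of a homomorphism $F\to M_t(\cP)$. So $C(k)$ is an image of the ring of invariants of $k$ matrices, which is finitely generated \cite{Pr2}. The characteristic polynomial $\chi_w$ of a word $w$ has coefficients in $C$, and $\chi_w(w)w$ is nilpotent in $P\otimes B$. By Shirshov's height theorem, $C(k)\cdot R(B)(k)$ is a finitely generated $C(k)$-module. Hence so is its submodule $\fa(k)$. Finally, by Newton's formulas, $\tau(x_i)^{t+1}$ lies in the ideal generated by the $\tau(x_i^j)$ with $j\geq2$.
\end{proof}

\section{The case of large characteristic}\label{sec:main}

\subsection{A complex that detects new identities}

Let $\Gamma\subseteq\Gamma'$ be T-ideals over an infinite field, and let $M=\Gamma'/\Gamma$. Adjoin two new variables $y,z$. Let $M^y$ be the part of the corresponding quotient, in the variables $X\cup\{y\}$, that is linear in $y$. Similarly, let $M^{y,z}$ be the part linear in both $y$ and $z$. Identify $V^{\otimes2}$ with the quadratic polynomials, and define
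\[
\cK_2(M)=M^{y,z}\otimes V^{\otimes2}\otimes V^{\otimes2}\ \xrightarrow{\ \partial\ }\ \cK_1(M)=M^y\otimes V^{\otimes2}\ \xrightarrow{\ \partial\ }\ \cK_0(M)=M
\]
by
\begin{align*}
\partial(m(y)\otimes q)&=m(q),\\
\partial(m(y,z)\otimes q\otimes q')&=m(y,q')\otimes q-m(q,y)\otimes q'.
\end{align*}
Then $\partial^2=0$. This is modelled on the Koszul complex of a right module over an operad \cite{Fr}, but we use only the formulas above. The complex is graded by multidegree in $X$, with finite dimensional components. Denote its homology by $H_i(M)$. A short exact sequence of such quotients $M$ gives a short exact sequence of complexes.

\begin{lem}\label{lem:detect}
Let $D\geq1$. If $H_1(F/\Gamma)$ vanishes in degrees greater than $D$, then $\Gamma$ is generated as a T-ideal by its elements of degree at most $D$.
\end{lem}

\begin{proof}
The sequence $H_1(F/\Gamma)\to H_0(\Gamma)\to H_0(F)$ is exact, and $H_0(F)$ is concentrated in degree $1$. So an element of $\Gamma$ of degree $e>D$ is a sum of elements $m(q)$, where $m(y)\in\Gamma$ has total degree $e-1$. Use induction on $e$.
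\end{proof}

\begin{lem}\label{lem:H1}
Over $L$, the homology $H_1(\fa)$ of the ideal in Lemma \ref{lem:absorb} vanishes in all large degrees.
\end{lem}

\begin{proof}
The complex $\cK(\fa)$ consists of $C$-modules and $C$-linear maps. Here $C$ involves only the variables $X$. Each $\cK_i(\fa)(k)$ is finitely generated over $C(k)$. Indeed, $\fa^y(k)$ and $\fa^{y,z}(k)$ are homogeneous components, with respect to $y$ and $z$, of the finitely generated graded modules $\fa(k+1)$ and $\fa(k+2)$.

Let $w=qw'$ be a word, with $q$ of length $2$ and $w'$ possibly empty. Let $\zeta=\sum_jm_j(y)\otimes q_j$ be a cycle, so that $\sum_jm_j(q_j)=0$. Since $\fa$ absorbs traces, the element $\sum_j\tau(zw')m_j(y)\otimes q_j\otimes q$ lies in $\cK_2(\fa)$. Its boundary is
\[
\tau(qw')\,\zeta-\tau(yw')\sum_jm_j(q_j)\otimes q=\tau(w)\,\zeta .
\]
Thus $\tau(w)$ annihilates $H_1(\fa)$. By Lemma \ref{lem:finite}, $H_1(\fa)(k)$ is finite dimensional for every $k$.

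Finally, $\cK_1(\fa)$ embeds in a sum of copies of $P\otimes V^{\otimes2}$. So $H_1(\fa)$ is a sum of Schur functors with at most $k=\dim B+2$ rows. Each of them contributes to $H_1(\fa)(k)$ in its own degree, and the claim follows.
\end{proof}

\subsection{Reduction of Theorems \ref{thm:main} and \ref{thm:matrix}}

Finitely many polynomials, and finitely many finite dimensional algebras with chosen bases, are defined over a finitely generated subring $\Lambda\subseteq L$. A homomorphism $\Lambda\to K$ then turns an algebra $A$ into a $K$-algebra $A_K$.

\begin{defn}
A statement holds for \underline{almost all $K$} if, for some such $\Lambda$, it holds for every homomorphism from $\Lambda$ to an infinite field $K$.
\end{defn}

We may always enlarge $\Lambda$ by finitely many elements of $L$. So finitely many statements that hold for almost all $K$ do so together. Since the rank of a matrix cannot rise under specialization, we always have
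\begin{equation}\label{eq:semi}
\dim R(A_K)_\alpha\leq\dim R(A)_\alpha .
\end{equation}

Both theorems follow from the next one.

\begin{thm}\label{thm:generic}
Let $A$ be a finite dimensional $L$-algebra. There is $D\geq1$ such that for almost all $K$:
\begin{enumerate}
\item $\dim R(A_K)_\alpha=\dim R(A)_\alpha$ for every multidegree $\alpha$.
\item $H_1(R(A_K))$ vanishes in degrees greater than $D$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:basis}
Let $f_1,\dots,f_m$ be a linear basis of the multilinear identities of $A$ in $x_1,\dots,x_e$, for all $e\leq D$. For almost all $K$, their specializations generate $T(A_K)$.
\end{cor}

\begin{proof}
Enlarge $\Lambda$ so that $D!$ is invertible and the $f_i$ stay linearly independent. By Part 1 they span the multilinear identities of $A_K$ of degree at most $D$. These imply all the identities of degree at most $D$, because $D!\neq0$ in $K$. Apply Part 2 and Lemma \ref{lem:detect}.
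\end{proof}

An extension of infinite fields changes neither the dimensions above nor the property of being a basis of identities. So we may take $K$ algebraically closed in the next two proofs. We use the following standard fact. If $\Lambda_0\subseteq\Lambda$ are finitely generated domains, there is $0\neq u\in\Lambda_0$ such that every homomorphism $\Lambda_0\to K$ that does not kill $u$ extends to $\Lambda$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal O$ be the finitely generated ring of structure constants of $d$-dimensional associative algebras. We show that for each prime $\mathfrak p$ of $\mathcal O$, some $N$ works for all the algebras given by homomorphisms $\mathcal O/\mathfrak p\to K$. Applied to the minimal primes, this gives the theorem. By Noetherian induction, assume it for all the primes strictly containing $\mathfrak p$.

If $\mathfrak p$ contains a prime number $p$, take $N=p$, and there is nothing to prove. Otherwise, let $L$ be an algebraic closure of the fraction field of $\Lambda_0=\mathcal O/\mathfrak p$. Apply Corollary \ref{cor:basis} to the universal algebra over $L$, with $\Lambda\supseteq\Lambda_0$. The number $D$ works for all the homomorphisms that do not kill $u$. The remaining ones factor through one of finitely many larger primes.
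\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:matrix}]
Take $L=\overline{\Q}$, $A=M_n(L)$ and $\Lambda_0=\Z$. The $f_i$ can be chosen with integer coefficients. Corollary \ref{cor:basis} gives Part 1, with $N=|u|$.

By Part 1 of Theorem \ref{thm:generic}, the surjection $R_n(\Z)/pR_n(\Z)\to R_n(\mathbb F_p)$ is between spaces of the same dimension in every multidegree. This gives Part 3.

For Part 2, consider the quotient of the free $\Z[1/N!]$-algebra by the T-ideal generated by the $f_i$. Each multihomogeneous component is a finitely generated module whose fibres all have the same dimension. So the quotient is torsion-free, and it embeds in $R_n(\Q)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:generic}}

We need two propositions. For the first, let $\Lambda\subseteq L$ be finitely generated, and form $V$, $P$ and $\cP=P\times\dots\times P$ over $\Lambda$.

\begin{defn}
A \underline{tensor module} is a finite direct sum $\cN$ of modules $P\otimes V^{\otimes c}$, on each of which $\cP$ acts through one of its projections. A $\Lambda$-submodule $M$ of $\cN$ or of $\cP$ is \underline{invariant} if it is multigraded and stable under linear substitutions. We write $LM$ for its $L$-span, and $M_K$ for the $K$-span of its image under $\Lambda\to K$.
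\end{defn}

In Subsection \ref{sub:free} we prove:

\begin{prop}\label{prop:free}
Let $C\subseteq\cP$ be an invariant subalgebra, and let $M$ be an invariant $C$-submodule of a tensor module. Assume that for every $k$, the algebra $LC(k)$ is finitely generated and $LM(k)$ is a finitely generated module over it. Then for almost all $K$,
\[
\dim(M_K)_\alpha=\dim(LM)_\alpha\qquad\text{for every }\alpha .
\]
\end{prop}

In Subsection \ref{sub:incl} we prove:

\begin{prop}\label{prop:incl}
Let $A,A'$ be finite dimensional $L$-algebras with $T(A)\subseteq T(A')$. Then $T(A_K)\subseteq T(A'_K)$ for almost all $K$.
\end{prop}

Assume these for now, and suppose that Theorem \ref{thm:generic} fails for some $A$. By Theorem \ref{thm:Kemer}, we may choose $A$ with $T(A)$ maximal. Clearly $A\neq0$. By Proposition \ref{prop:incl}, applied in both directions, the truth of Theorem \ref{thm:generic} depends only on $T(A)$. So we may replace $A$ by the product $B$ of \S\ref{sec:Kemer}.

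Let $f$ and $\fa$ be as in Lemma \ref{lem:absorb}. The T-ideal generated by $T(B)$ and $f$ is $T(B')$ for a finite dimensional $B'$. It is larger than $T(B)$, so Theorem \ref{thm:generic} holds for $B'$. Over $L$ we have the exact sequence
\[
0\to\fa\to R(B)\to R(B')\to0 .
\]

Choose $\Lambda$ over which $B$, $B'$, $f$ and the $\tau_i$ are defined. Let $C_\Lambda$ be the $\Lambda$-algebra generated by the traces of words. Let $\fa_\Lambda\subseteq P\otimes B$ be the $\Lambda$-span of the elements $v\,f(w_1,w_2,\dots)\,v'$, where the $w_j$ are words and $v,v'$ are possibly empty words. By (\ref{eq:absorb}), this is a $C_\Lambda$-module. Since $f$ is multilinear, $\fa_K=(\fa_\Lambda)_K$ is the image in $R(B_K)$ of the T-ideal generated by $f$.

The three modules
\[
\fa_\Lambda,\qquad\partial\cK_1(\fa_\Lambda),\qquad\partial\cK_2(\fa_\Lambda)
\]
are invariant $C_\Lambda$-submodules of tensor modules. By Lemma \ref{lem:finite} and the first paragraph of the proof of Lemma \ref{lem:H1}, Proposition \ref{prop:free} applies to them. So for almost all $K$, and in every multidegree, the spaces $\fa_K$, $\partial\cK_1(\fa_K)$ and $\partial\cK_2(\fa_K)$ have the same dimensions as over $L$. The same holds for $\cK_1(\fa_K)$, whose dimensions are determined by those of $\fa_K$. Therefore
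\begin{equation}\label{eq:sameH}
\dim H_1(\fa_K)_\alpha=\dim H_1(\fa)_\alpha\qquad\text{for every }\alpha .
\end{equation}

By Proposition \ref{prop:incl}, for almost all $K$ there is a natural surjection $R(B_K)\to R(B'_K)$. It kills $\fa_K$, because $f$ is an identity of $B'_K$. Hence
\begin{align*}
\dim R(B_K)_\alpha&\geq\dim(\fa_K)_\alpha+\dim R(B'_K)_\alpha\\
&=\dim\fa_\alpha+\dim R(B')_\alpha=\dim R(B)_\alpha .
\end{align*}
By (\ref{eq:semi}), equality holds. This proves Part 1 for $B$, and it shows that
\[
0\to\fa_K\to R(B_K)\to R(B'_K)\to0
\]
is exact. So $H_1(\fa_K)\to H_1(R(B_K))\to H_1(R(B'_K))$ is exact as well. The first term vanishes above a degree that does not depend on $K$, by (\ref{eq:sameH}) and Lemma \ref{lem:H1}. The last term does so by the choice of $B$. This proves Part 2 for $B$, a contradiction. It remains to prove the two propositions.

\subsection{Proof of Proposition \ref{prop:free}}\label{sub:free}

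In finitely many variables the proposition is a case of generic freeness. We use it in the following form \cite[Lemma 8.1]{HR}.

\begin{lem}[Hochster--Roberts]\label{lem:HR}
Let $\Lambda$ be a Noetherian domain, $C'$ a finitely generated commutative $\Lambda$-algebra, and $P'$ a finitely generated commutative $C'$-algebra. Let $E$ be a finitely generated $P'$-module and $M'\subseteq E$ a finitely generated $C'$-submodule. Then $E/M'$ becomes free after inverting a non-zero element of $\Lambda$.
\end{lem}

We apply this lemma to highest weight vectors, which live in boundedly many variables, and then rebuild the whole module from them. A similar passage, for a fixed group, underlies the results on good filtrations in \cite{FK}.

For a partition $\lambda$ with column lengths $\mu_1,\mu_2,\dots$, denote
\[
E_\lambda=\bigotimes_j{\textstyle\bigwedge}^{\mu_j}V,\qquad e_\lambda=\bigotimes_j(x_1\wedge\dots\wedge x_{\mu_j}).
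\]
All the weights of $E_\lambda$ are dominated by $\lambda$, and $e_\lambda$ spans the $\lambda$-weight space. Over a field $K$, let $\nabla(\lambda)$ be the Schur (dual Weyl) module of $GL_n$. We need the following facts (see \cite{ABW} and \cite[II.2 and II.4]{Ja}).
\begin{enumerate}
\item[(a)] The character of $\nabla(\lambda)$ does not depend on $K$, and $\nabla(\lambda)$ is a quotient of $E_\lambda(n)\otimes K$.
\item[(b)] For any module $Y$, the space $\mathrm{Hom}(Y,\nabla(\lambda))$ embeds in the dual of the $\lambda$-weight space of $Y$.
\item[(c)] Let $\lambda^1,\lambda^2,\dots$ be the partitions of $e$ with at most $n$ rows, in an increasing order that refines dominance. A direct sum of tensor products of symmetric powers, of total degree $e$, has a filtration $0=Y_0\subseteq Y_1\subseteq\cdots$ in which $Y_j/Y_{j-1}$ is a direct sum of copies of $\nabla(\lambda^j)$.
\end{enumerate}

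\begin{lem}\label{lem:lower}
Let $Y$ be as in (c), and let $Y'\subseteq Y$ be a submodule. Suppose that for each $\lambda$ there are $m_\lambda$ homomorphisms $E_\lambda(n)\otimes K\to Y'$ whose values at $e_\lambda$ are linearly independent. Then, weight by weight,
\[
\mathrm{ch}\,Y'\geq\sum_\lambda m_\lambda\,\mathrm{ch}\,\nabla(\lambda).
\]
\end{lem}

\begin{proof}
Let $\lambda=\lambda^j$, and let $\phi$ be one of the given homomorphisms. For $i>j$, the partition $\lambda^i$ is not a weight of $E_\lambda$. By (b), the image of $\phi$ lies in $Y_j$.

Write $Y_j/Y_{j-1}=\nabla(\lambda)\otimes W$. By (a) and (b), the surjection $\pi$ onto $\nabla(\lambda)$ spans the homomorphisms from $E_\lambda(n)\otimes K$ to $\nabla(\lambda)$. So modulo $Y_{j-1}$ we have $\phi=\pi\otimes w_\phi$ for some $w_\phi\in W$. As $\lambda$ is not a weight of $Y_{j-1}$, the $m_\lambda$ vectors $w_\phi$ are linearly independent. Hence $(Y'\cap Y_j)/(Y'\cap Y_{j-1})$ contains $m_\lambda$ copies of $\nabla(\lambda)$.
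\end{proof}

Now let $C$ and $M\subseteq\cN$ be as in the proposition.

\begin{defn}
An element of $M$ is \underline{liftable} of weight $\lambda$ if it equals $\phi(e_\lambda)$ for a homomorphism of polynomial functors $\phi:LE_\lambda\to LM$ with $\phi(E_\lambda)\subseteq M$. We use the same term in $C$.
\end{defn}

Such a $\phi$ specializes, for every $K$ and $n$, to a homomorphism of $GL_n$-modules with image in $M_K$. We make two observations.
\begin{itemize}
\item The product of liftable elements of $C$ and $M$ is liftable, and so is the product of two liftable elements of $C$. Indeed, reordering the columns identifies $E_{\lambda+\lambda'}$ with $E_\lambda\otimes E_{\lambda'}$, and $e_{\lambda+\lambda'}$ with $e_\lambda\otimes e_{\lambda'}$.
\item Any given highest weight vector of $LM$ or $LC$ becomes liftable after enlarging $\Lambda$. By complete reducibility it is $\phi(e_\lambda)$ for some $\phi$ over $L$. The module $E_\lambda$ is spanned by the images of one multilinear element $\epsilon$ under substitutions of variables for variables. So it is enough to arrange that $\phi(\epsilon)$ is defined over $\Lambda$.
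\end{itemize}

Choose $k$ such that all the partitions occurring in $L\cN$ and $L\cP$ have at most $k$ rows. Let $U\leq GL_k(L)$ be the upper unitriangular group. By the theorem of Had\v ziev and Grosshans \cite{Gro}, the algebra $LC(k)^U$ is finitely generated, and $LM(k)^U$ is a finitely generated module over it. Choose generators that are weight vectors, and enlarge $\Lambda$ so that they are liftable. Let $C'$ be the $\Lambda$-algebra, and $M'$ the $C'$-module, that they generate. Then $M'$ is spanned by liftable elements. The rank of its $\lambda$-weight space $M'_\lambda$ is the multiplicity $m_\lambda$ of the Schur functor of $\lambda$ in $LM$.

By Lemma \ref{lem:HR}, we may assume that $\cN(k)/M'$ is free over $\Lambda$. Then every $M'_\lambda$ is a direct summand of $\cN_\lambda$. So for every homomorphism $\Lambda\to K$ and every $\lambda$, there are $m_\lambda$ liftable elements of weight $\lambda$ whose images are linearly independent over $K$. This is the last time that we enlarge $\Lambda$.

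Fix any $n\geq k$ and any degree $e$. Let $Y$ be the part of $\cN(n)\otimes K$ of degree $e$; it is as in (c). Let $Y'\subseteq M_K$ be the sum of the images of the specialized maps $\phi$ of that degree. Lemma \ref{lem:lower} and (a) give $\dim(M_K)_\alpha\geq\dim(LM)_\alpha$ for all $\alpha$ of degree $e$ in $n$ variables. The opposite inequality holds because ranks cannot rise under specialization. Since $n$ and $e$ were arbitrary, the proposition follows. \qed

\subsection{Proof of Proposition \ref{prop:incl}}\label{sub:incl}

Throughout this subsection, $A$ and $A'$ are finite dimensional $L$-algebras with $T(A)\subseteq T(A')$, and $h=\dim\hat A$. We are going to prove the following.

\begin{prop}\label{prop:section}
There is a finite dimensional commutative $L$-algebra $\Delta$ such that $A'$ is a quotient of a subalgebra of $A\otimes\Delta$.
\end{prop}

This implies Proposition \ref{prop:incl}. Indeed, the subalgebra, its embedding and its map onto $A'$ are defined over some $\Lambda$. After we invert two minors, the maps stay injective and surjective under every specialization. Since $K$ is infinite, $A_K\otimes\Delta_K$ satisfies the identities of $A_K$.

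Let $Q$ be a finite quiver whose vertices are $0,1,\dots,v$. A \underline{representation} of $Q$ in $A$ consists of orthogonal idempotents $\varepsilon_1,\dots,\varepsilon_v\in A$, possibly zero, and an element of $\varepsilon_aA\varepsilon_b$ for each arrow from $a$ to $b$. Here $\varepsilon_0=1-\sum_{a\geq1}\varepsilon_a\in\hat A$. A linear combination of paths is \underline{homogeneous} if its paths have the same endpoints and use each arrow the same number of times.

\begin{lem}\label{lem:quiver}
Let $g=\sum c_\gamma\gamma$ be homogeneous of length $\ell\geq1$. If $g$ vanishes in all the representations of $Q$ in $A$, then it vanishes in all the representations of $Q$ in $A'$.
\end{lem}

\begin{proof}
Let a path $\gamma=\beta_1\cdots\beta_\ell$ pass through the vertices $\gamma_0,\dots,\gamma_\ell$. Denote
\[
\phi_\gamma(\theta_0,\dots,\theta_\ell)=\prod_{(i,j):\,\gamma_i\neq\gamma_j}(\theta_i-\theta_j)^{2h}\prod_{j:\,\gamma_j\neq0}\theta_j^{h}.
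\]
Take a variable $y$, and a variable $z_\beta$ for each arrow $\beta$. Let $\gamma^*$ be obtained from $\phi_\gamma$ by the linear map
\[
\theta_0^{k_0}\cdots\theta_\ell^{k_\ell}\mapsto y^{k_0}z_{\beta_1}y^{k_1}\cdots z_{\beta_\ell}y^{k_\ell},
\]
and put $g^*=\sum c_\gamma\gamma^*$.

Given a representation in $A'$, substitute $y=\sum_aa\,\varepsilon_a$ and $z_\beta=\beta$. Then $\gamma^*$ becomes $\phi_\gamma(\gamma_0,\dots,\gamma_\ell)\,\gamma$. This scalar is non-zero, and by homogeneity it is the same for all $\gamma$. So it suffices to show that $g^*\in T(A)$.

Let $y$ and the $z_\beta$ take any values in $A$. Write $1=\sum_\eta\pi_\eta$ in $\hat A$, where the $\pi_\eta$ are the spectral idempotents of $y$. Thus $(y-\eta)^h\pi_\eta=0$, and $\pi_\eta\in A$ for $\eta\neq0$. Inserting this sum in each of the $\ell+1$ positions of $y$, we split $g^*$ into terms indexed by $(\gamma,\eta_0,\dots,\eta_\ell)$. By the choice of $\phi_\gamma$, a term vanishes if $\eta_i=\eta_j$ while $\gamma_i\neq\gamma_j$, or if $\eta_j=0$ while $\gamma_j\neq0$. So in the remaining terms $\gamma_j=\nu(\eta_j)$, for a function $\nu$ on the eigenvalues that occur, with $\nu(0)=0$ if $0$ occurs.

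Group these terms according to $\nu$ and to the numbers $m_\eta=\#\{j\mid\eta_j=\eta\}$. Give the variable $\theta_j$ the label $\eta_j$. Within one group, all the $\phi_\gamma$ are the same polynomial in the labelled variables, and it is symmetric in the variables of each label. Symmetric tensors are spanned by pure powers. So this polynomial is a linear combination of products $\prod_j\psi_{\eta_j}(\theta_j)$, where the $\psi_\eta$ are polynomials in one variable. It is therefore enough to show that
\begin{equation}\label{eq:group}
\sum c_\gamma\,u_{\eta_0}z_{\beta_1}u_{\eta_1}\cdots z_{\beta_\ell}u_{\eta_\ell}=0,\qquad\text{where }u_\eta=\psi_\eta(y)\pi_\eta,
\end{equation}
and the sum runs over the group.

For scalars $\kappa_\eta$ put $\bar u_a=\sum_{\nu(\eta)=a}\kappa_\eta u_\eta$. The left side of (\ref{eq:group}) is the coefficient of $\prod\kappa_\eta^{m_\eta}$ in
\[
\sum_\gamma c_\gamma\,\bar u_{\gamma_0}z_{\beta_1}\bar u_{\gamma_1}\cdots z_{\beta_\ell}\bar u_{\gamma_\ell}.
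\]
Consider the representation with $\varepsilon_a=\sum_{\nu(\eta)=a}\pi_\eta$ for $a\geq1$, in which an arrow $\beta$ from $a$ to $b$ goes to $\varepsilon_az_\beta\bar u_b$. The last sum is $\bar u_{\gamma_0}$ times the value of $g$ in this representation. So it is zero for all the $\kappa_\eta$, and (\ref{eq:group}) follows.
\end{proof}

Write $A'=S\oplus J$, where $J$ is the radical, $J^{s+1}=0$, and $S=\prod_{a=1}^vM_{n_a}(L)$. Let $e_a$ be the matrix unit $e_{11}$ of the $a$-th block, and let $e_0=1-1_S$. Let $Q$ be the quiver whose arrows from $a$ to $b$ form a basis of $e_aJe_b$.

Let $\cB$ be the algebra generated by $S$ and by the arrows, subject only to $\beta=e_a\beta e_b$ for each arrow $\beta$ from $a$ to $b$. It is graded by the number of arrows, and its components $\cB_j$ are finite dimensional. There is an obvious surjection $\sigma:\cB\to A'$, which kills $\cB_j$ for $j>s$. Let $I$ be the intersection of the kernels of all the homomorphisms $\cB\to A$.

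\begin{lem}\label{lem:kernel}
We have $\sigma(I)=0$.
\end{lem}

\begin{proof}
The ideal $I$ is stable under rescaling the arrows. Multiplying by matrix units, we see that it is generated by homogeneous combinations $g$ of paths of $Q$. The trivial paths $e_a$, for $a\geq1$, are allowed here. Fix such a $g\in I$.

Let $\tilde Q$ be obtained from $Q$ by attaching at each vertex $a\geq1$ an oriented cycle $q_a=c_1\cdots c_{n_a}$, which passes through $n_a-1$ new vertices. Put $q_0=1$. Let $\tilde g$ be obtained from $g$ by replacing each arrow $\beta$ from $a$ to $b$ with $q_a^h\beta q_b^h$. If $g=e_a$, let $\tilde g=q_a^h$. Then $\tilde g$ is homogeneous of positive length.

Take a representation of $\tilde Q$ in $A$, and fix $a\geq1$. By Fitting's lemma there is an idempotent $\varepsilon$, a polynomial in $q_a$ without constant term, such that $q_a^h=\varepsilon q_a^h$ and $\varepsilon q_a$ has an inverse $\bar q$ in $\varepsilon A\varepsilon$. Denote
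\[
u_i=\varepsilon\,c_1\cdots c_{i-1},\qquad u'_i=c_i\cdots c_{n_a}\bar q\qquad(1\leq i\leq n_a).
\]
Then $u_iu'_i=\varepsilon$, while $u_iu'_j=0$ for $i\neq j$, since the two factors meet at different vertices. So the elements $u'_iu_j$ multiply as matrix units, and $u'_1u_1=\varepsilon$.

Doing this for all $a$ gives a homomorphism $S\to A$ whose image is orthogonal to $\varepsilon_0$. It extends to $\cB$ by $\beta\mapsto q_a^h\beta q_b^h$. Since $g\in I$, we conclude that $\tilde g$ vanishes in the given representation. (When $g=e_a$ we get $\varepsilon=0$, and hence $q_a^h=0$.)

By Lemma \ref{lem:quiver}, $\tilde g$ vanishes in every representation of $\tilde Q$ in $A'$. Send the vertices of the $a$-th cycle to the diagonal matrix units of the $a$-th block, and its arrows to $e_{12},e_{23},\dots,e_{n_a1}$. Send each arrow $\beta$ of $Q$ to $\sigma(\beta)$. Then $q_a$ goes to $e_a$, and $\tilde g$ goes to $\sigma(g)$. Hence $\sigma(g)=0$.
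\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:section}]
The space $\cB_0\oplus\dots\oplus\cB_s$ is finite dimensional. So there are homomorphisms $\rho_1,\dots,\rho_r:\cB\to A$ whose common kernel meets it exactly in $I$. Let $\Delta$ be the product of $r$ copies of $L[\delta]/(\delta^{s+1})$. Define a homomorphism
\[
\rho:\cB\to A\otimes\Delta,\qquad\rho(b)=\delta^j\,(\rho_1(b),\dots,\rho_r(b))\quad\text{for }b\in\cB_j .
\]
Its kernel lies in $I+\sum_{j>s}\cB_j$. By Lemma \ref{lem:kernel}, $\sigma$ factors through $\rho(\cB)$.
\end{proof}

This completes the proofs of Theorems \ref{thm:generic}, \ref{thm:main} and \ref{thm:matrix}.

\section{Some remarks regarding large $p$ versus small $p$}\label{sec:remarks}

\subsection{Torsion in relatively free rings}

Kemer's representability theorem also survives in large characteristic, with no bound on the number of generators.

\begin{cor}
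Let $g_1,\dots,g_l$ be multilinear polynomials with integer coefficients which imply a Capelli identity over $\Q$. Then for all but finitely many primes $p$:
\begin{enumerate}
\item The variety that they define over $\overline{\mathbb F}_p$ is generated by a finite dimensional algebra.
\item The free ring of countable rank in the variety of rings that they define has no $p$-torsion.
\end{enumerate}
\end{cor}

\begin{proof}
Over $L=\overline\Q$, the $g_j$ generate $T(A)$ for a finite dimensional $A$. They and the polynomials $f_i$ of Corollary \ref{cor:basis} are consequences of one another over $L$, hence over some $\Lambda$. So the $g_j$ generate $T(A_K)$ for almost all $K$, which gives Part 1. By Theorem \ref{thm:generic}, each multihomogeneous component of the free ring has the same dimension modulo $p$ as over $\Q$. This gives Part 2.
\end{proof}

\subsection{The universal representation}

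Let $\hat F$ be a free pro-$p$ group of finite rank. We identify $\Z_p[[\hat F]]$ with a ring of non-commutative power series by sending the generators to the elements $1+x_i$. The universal representation \cite{Zu,BZ} sends $1+x_i$ to $1+\xi_i$, where the $\xi_i$ are generic $n\times n$ matrices over a ring of power series with coefficients in $\Z_p$. Its kernel in $\hat F$ consists of the words that vanish on the first congruence subgroup of $GL_n$ over every pro-$p$ ring. Taking coefficients in $\mathbb F_p$ instead, one gets the words that do so over every pro-$p$ ring of characteristic $p$. For large $p$, one finite set of polynomials describes both kernels.

\begin{cor}
Let $N$ and $f_1,\dots,f_m$ be as in Theorem \ref{thm:matrix}, and let $p>N$. Let $\mathcal I$ be the closed ideal of $\Z_p[[\hat F]]$ generated by the values of the $f_i$ on elements of $\hat F$. Then $w\in\hat F$ lies in the kernel of the universal representation over $\Z_p$ if and only if $w-1\in\mathcal I$. It lies in the kernel over $\mathbb F_p$ if and only if $w-1\in\mathcal I+p\Z_p[[\hat F]]$.
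\end{cor}

\begin{proof}
A power series vanishes on the generic matrices exactly when its homogeneous components do. By Theorem \ref{thm:matrix}, over $\Z_p$ and over $\mathbb F_p$ alike, such components are consequences of the $f_i$. The $f_i$ are multilinear and $\hat F$ spans a dense submodule, so these consequences lie in $\mathcal I$, respectively in its reduction modulo $p$. Conversely, the $f_i$ vanish on all $n\times n$ matrices.
\end{proof}

\subsection{Where large $p$ is used}

Each step of the induction inverts finitely many elements. They come from the polynomial $f$, from the generators of the highest weight vectors, from Lemma \ref{lem:HR} and from Proposition \ref{prop:section}. Some primes really have to be excluded, by the counterexamples to Procesi's question in \cite{Sch,KA}.

The absorption of traces cannot be dropped from the argument either. Without the module structure, Proposition \ref{prop:free} fails at every prime. For example, the exact differentials form an invariant subgroup of $\mathrm{Sym}(V)\otimes V$, and its dimension drops modulo every $p$ because $d(x^p)=p\,x^{p-1}dx$. For this reason we make no claim about the Lie ring generated by the generic matrices, on which Zubkov's argument rests. In particular, we do not know whether the pro-$p$ identities of $GL_n$ follow from finitely many group words when $p\gg n$.

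\end{document}
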